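\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ml}{\mathrm{ml}}
\newcommand{\spn}{\mathrm{span}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Power-Sum Decomposition up to the Tensor Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of $n$-variate polynomials $A_1,\dots,A_m$ of degree $K$ from $P=\sum_t A_t^d$. Bafna, Hsieh, Kothari and Xu solved this problem in polynomial time for random and for smoothed components. They handle $n/\mathrm{polylog}(n)$ cubes of quadratics, and about $n^{2d/15}$ components when $K$ is large.

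For random components and all $K\ge2$, $d\ge3$, we give a polynomial-time algorithm for $m\le n^{Kd/2}/\mathrm{polylog}(n)$. For cubes of quadratics this is $n^3/\mathrm{polylog}(n)$. The algorithm reaches any desired accuracy and tolerates inverse polynomial noise. A larger exponent would break the spectral threshold for random tensor decomposition.

For smoothed components and exact input, a second algorithm improves the earlier range for every $K$ and $d$. For large $d$, the exponent grows from $2d/9$ to about $0.343d$ for quadratics, and from $2d/15$ to about $d/4$ for large $K$. For cubes of quadratics it handles $\Omega(n)$ components. Reaching the tensor threshold in the smoothed model remains open.
\end{abstract}

\section{Introduction}

In the power-sum decomposition problem we are given $P=\sum_{t\le m}A_t^d$, where the $A_t$ are unknown polynomials of degree $K$ in $n$ variables, and we must find the $A_t$. The case $K=1$ is symmetric tensor decomposition. The case $K=2$ asks for the covariances of a mixture of centered Gaussians given its moments of order $2d$~\cite{GHK15}. For general $K$ it is a reconstruction problem for depth-four circuits~\cite{GKS20}. We fix $K\ge2$ and $d\ge3$ and ask how large $m$ can be.

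\paragraph{The Tensor Threshold}
Each $A_t$ is a vector with $\Theta(n^K)$ coordinates, and $P$ is a linear image of the tensor $\sum_tA_t^{\otimes d}$. So power-sum decomposition is at least as hard as decomposing an order-$d$ tensor in dimension $\Theta(n^K)$. For random tensors in dimension $M$, known polynomial-time algorithms stop at the \emph{spectral threshold} of $M^{d/2}$ components (see~\cite{MSS16,JMX26}). Low-degree lower bounds suggest that this is necessary~\cite{Wei23}. The natural target for power sums is therefore $n^{Kd/2}$.

\paragraph{The Bafna--Hsieh--Kothari--Xu Algorithm}
Building on~\cite{GHK15,GKS20}, the paper~\cite{BHKX22} (BHKX below) recovers the span of powers of the $A_t$ from partial derivatives of $P$, and uses it to reduce to tensor decomposition. It handles $n/\mathrm{polylog}(n)$ cubes of quadratics, where the target is $n^3$. For large $K$ its exponent tends to $2d/15$ and does not grow with $K$. BHKX ask whether $n^2$ cubes of quadratics are within reach. They also ask whether one can handle $n^{f(K)d}$ components for some $f(K)\to\infty$.

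\paragraph{This Work}
We answer both questions for random components by reaching the target $n^{Kd/2}$ up to logarithmic factors. We also improve the bounds for smoothed components.

\subsection{Our results}

We write $\|f\|$ for the Euclidean norm of the coefficient vector of a polynomial $f$. Both algorithms are given $m$, and $n$ is assumed to be large.

\begin{theorem}[Decomposing Power-Sums of Random Polynomials]\label{thm:random}
For all $K\ge2$ and $d\ge3$ there are a constant $C$ and a randomized algorithm with the following guarantee. Let
\[
m\le n^{Kd/2}/\log^Cn .
\]
Let $A_1,\dots,A_m$ have degree at most $K$. Suppose that their coefficients on multilinear monomials of degree $K$ are independent $\mathcal N(0,1)$ variables, and that all other coefficients are arbitrary numbers in $[-n,n]$. The input is $\tau>0$ and a rational polynomial $\widehat P=\sum_tA_t^d+E$, where $E$ is arbitrary with $\|E\|\le n^{-C}$. With probability $1-o(1)$, the algorithm outputs $\widetilde A_1,\dots,\widetilde A_m$ such that, after reordering,
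\[
\max_t\|\widetilde A_t-\sigma_tA_t\|\le n^C\|E\|+\tau
\]
for signs $\sigma_t$ with $\sigma_t^d=1$. Its running time is polynomial in $n$, the input size and $\log(1/\tau)$.
\end{theorem}

An algorithm for $m=n^{Kd/2+\epsilon}$ would decompose random Gaussian tensors beyond the spectral threshold. Indeed, given $\sum_t\ip{a_t,z}^d$, substituting the monomials of degree $K$ for the coordinates of $z$ produces a random power sum with the same components.

\begin{corollary}[Learning Mixtures with Random Covariances]
Let $m\le n^3/\log^Cn$ and $\Sigma_t=I+G_t/(4\sqrt n)$, where the $G_t$ are independent symmetric matrices with independent $\mathcal N(0,1)$ entries on and above the diagonal. With probability $1-o(1)$, the $\Sigma_t$ are positive definite and can be learned to error $\epsilon$ from $\frac1m\sum_t\mathcal N(0,\Sigma_t)$ with $\mathrm{poly}(n/\epsilon)$ samples and time.
\end{corollary}

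\begin{proof}
With high probability $\|G_t\|\le3\sqrt n$ for all $t$. The sixth moment in direction $x$ is $\frac{15}m\sum_t(x^\top\Sigma_tx)^3$. Polynomially many samples estimate its coefficients to any inverse polynomial accuracy. Apply Theorem~\ref{thm:random} to $A_t=2\sqrt n\,x^\top\Sigma_tx$.
\end{proof}

\paragraph{Smoothed Components}
Call $k$ \emph{admissible} if $1\le k\le d-2$ and $k(K-1)<K(d-k)$, or if $(d,k)=(3,2)$. Put
\[
\gamma(K,d)=\max_{k\text{ admissible}}\frac{Kk(d-k)}{Kd-k}.
\]

\begin{theorem}[Decomposing Power-Sums of Smoothed Polynomials]\label{thm:smoothed}
For all $K\ge2$ and $d\ge3$ there are $c>0$ and a randomized polynomial-time algorithm with the following guarantee. For each $m\le c\,n^{\gamma(K,d)}$ there is a nonzero polynomial $\Psi$ of degree $n^{O(1)}$ in the coefficients of $m$ forms of degree $K$. Whenever $A_1,\dots,A_m$ are rational and $\Psi(A)\ne0$, the algorithm recovers them exactly from $\sum_tA_t^d$, up to order and, for even $d$, signs.
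\end{theorem}

Suppose each coefficient of an arbitrary instance receives an independent rational perturbation that takes no value with probability above $n^{-C}$. A finely rounded $\mathcal N(0,\rho^2)$ variable is an example. For large $C$, the Schwartz--Zippel lemma gives $\Psi\ne0$ with probability $1-o(1)$. Inhomogeneous polynomials are covered by homogenizing.

\subsection{Discussion and comparison to prior works}

The table lists the exponent of $n$ in the number of components. The first and third columns hold up to logarithmic factors and the second up to a constant. The first column also requires $3\mid d$.

\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|c|c|c}
 & BHKX (both models) & Smoothed, Thm.~\ref{thm:smoothed} & Random, Thm.~\ref{thm:random}\\\hline
$K=2,\ d=3$ & $1$ & $1$ & $3$\\
$K=2,\ d=6$ & $2$ & $2$ & $6$\\
$K=2,\ d=9$ & $2$ & $40/13$ & $9$\\
$K=2$, large $d$ & $2d/9$ & $(6-4\sqrt2)d-O(1/d)$ & $d$\\
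$K\ge3$ & $\frac{2Kd}{3(5K-4)}$ & $>\frac{d^2-1}{4d}$ & $Kd/2$
\end{tabular}
\end{center}

The choice $k=\lfloor d/2\rfloor$ is always admissible and gives $\gamma>\frac{d^2-1}{4d}\ge\frac{2d}9\ge\frac{2Kd}{3(5K-4)}$. So Theorem~\ref{thm:smoothed} removes the logarithmic loss in the first two rows and raises the exponent in every other case of BHKX.

Other work addresses different aspects of the problem. Generic identifiability for powers of quadratics is known far beyond $n$ components, but without an algorithm~\cite{BCOM22}. The semidefinite algorithm of~\cite{Blo23} also needs $\sum_tA_t^2$ as input, and a condition on its Gram spectrahedron. The framework of~\cite{CGKMS24} tolerates noise under assumptions on singular values. The worst-case algorithms of~\cite{KST26} recover the summands when $d$ is polynomially large in $m$.

\paragraph{Open Questions}
Our smoothed bound falls well short of the random one. In particular, we do not know how to decompose $n^{1+\epsilon}$ smoothed cubes of quadratics. Theorem~\ref{thm:smoothed} also needs exact input. Tolerating inverse polynomial noise in that model was asked for by BHKX and is not settled here; see also the corrected version of~\cite{BEG24}.

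\subsection{Brief overview of our techniques}

For random components we treat the effect of symmetrization as noise. We certify that this noise is small by the Cauchy--Schwarz argument of Ge and Ma~\cite{GM15}, and use the rounding theorem of Ma, Shi and Steurer~\cite{MSS16}. Power iteration and a local method then remove the error, in the spirit of~\cite{AGJ15}. Our matrix estimates use the separator bound for graph matrices~\cite{AMP16}. We prove the version we need by iterating the noncommutative Khintchine inequality, as in~\cite{BLNH24}.

For smoothed components we keep the restricted partial derivatives of~\cite{GKS20,BHKX22}. We take fewer derivatives, and replace the random matrix analysis by explicit specializations and an argument of Nenashev~\cite{Nen17}.

\section{Technical Overview}

Consider cubes of random quadratics, scaled so that $\|A_t\|\approx1$, and let $N=\Theta(n^2)$.

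\paragraph{Symmetrization as Noise}
Split the variables into three groups, and keep the coefficients of $P$ on multilinear monomials with two variables in each group. They form a tensor of order three. Each entry is a sum over the $15$ perfect matchings of six variables. The matching that stays inside the groups contributes a random tensor $\sum_ta_t^1\otimes a_t^2\otimes a_t^3$ of rank at most $m$. The other $14$ contribute tensors whose Frobenius norm is as large as that of the signal. Their $N\times N^2$ flattenings have norm at least about $\sqrt{m/N}$, so noise guarantees stated in that norm stop at $m\approx N$. However, sum-of-squares proves that these tensors have small injective norm for all $m\ll N^{3/2}$. This gives approximate components.

\paragraph{From Approximate to Exact}
The noise is present even when $E=0$, so this step alone cannot be exact. Power iteration lowers the error in each component below $N^{-1/4}$. We show that at this distance the Jacobian of $(A_t)\mapsto\sum_tA_t^3$ is almost constant on a suitable convex set. A projected Newton iteration then converges to the multilinear coefficients within one group. All other coefficients follow from linear systems.

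\paragraph{The Smoothed Case}
Derivatives of order $k$, restricted to a few variables, span one graded piece of the ideal generated by the restricted $A_t^{d-k}$. BHKX take $k=2d/3$, which brings in syzygies that are costly to analyze. For admissible $k\le d-2$ there are none in the relevant degree. We obtain $\spn\{A_t^{d-k}\}$ by dividing by a power of one variable. A further linear system and one diagonalization separate the components.

\section{Preliminaries and Notation}

Implicit constants depend only on $K$ and $d$. For matrices, $\|\cdot\|$ is the spectral norm, and $[f_t]$ is the matrix with columns $f_1,\dots,f_m$. We write $x_S=\prod_{i\in S}x_i$, and $\ml(f)$ for the multilinear part of $f$. For a tensor $T$ of order $d$ we put $T(z)=\ip{T,z^1\otimes\dots\otimes z^d}$. The vector $T(z^{-j})$ is obtained by contracting all modes except the $j$th.

\paragraph{Products}
On forms of bounded degree, the linear map $f\otimes g\mapsto fg$ has norm $O(1)$, since each monomial has $O(1)$ factorizations. Bombieri's inequality~\cite{BBEM90} gives the reverse bound for products of forms, with a constant depending only on the degrees:
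\begin{equation}\label{eq:bombieri}
\|fg\|\ge\Omega(1)\,\|f\|\,\|g\| .
\end{equation}

\paragraph{Sum-of-Squares}
We write $\mathcal A\vdash p\le q$ if $p\le q$ has a sum-of-squares proof of degree $O(1)$ from the constraints $\mathcal A$. Let $\mathcal U=\{\|z^j\|^2=1:j\in[d]\}$. For polynomials $p$ and vectors of polynomials $u,v$, we use the standard facts
\[
\vdash 2p-1\le p^2,\qquad \vdash 2u^\top Mv\le\|M\|(\|u\|^2+\|v\|^2),\qquad \mathcal U\vdash\ip{u,z^j}^2\le\|u\|^2 .
\]

\begin{fact}[{\cite[Theorem 5.2]{MSS16}}]\label{fact:mss}
Let $\epsilon$ be smaller than a constant, $Q$ a polynomial map of constant degree, and $\mathcal A$ a system of polynomial inequalities in $z$. Let $v_1,\dots,v_m$ satisfy $\mathcal A$. Suppose the vectors $b_t=Q(v_t)$ have norm at least $1-\epsilon$, that $\|\sum_tb_tb_t^\top\|\le1+\epsilon$, and that
\[
\mathcal A\vdash\sum_t\ip{b_t,Q(z)}^4\ge(1-\epsilon)\|Q(z)\|^4 .
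\]
Given $\mathcal A$ and $Q$, a polynomial-time algorithm outputs with high probability unit vectors $b'_1,\dots,b'_m$ such that $\{b_t^{\otimes2}\}$ and $\{(b'_t)^{\otimes2}\}$ are at Hausdorff distance $O(\sqrt\epsilon)$.
\end{fact}

\begin{fact}[Noncommutative Khintchine inequality~\cite{Buc01}]\label{fact:nck}
Let $g_i$ be independent standard Gaussians, $M_i$ fixed matrices, $p$ an even integer, and $\|\cdot\|_p$ the Schatten norm. Then
\[
\E\Big\|\sum_ig_iM_i\Big\|_p^p\le p^{p/2}\Big(\big\|[M_1\ M_2\ \cdots]\big\|_p^p+\big\|[M_1^\top\ M_2^\top\ \cdots]\big\|_p^p\Big).
\]
\end{fact}

\section{Decomposing Power-Sums of Random Polynomials}\label{sec:random}

Fix disjoint sets $X_1,\dots,X_d$ of $\lfloor n/d\rfloor$ variables each, and put $Z=X_d$. Let
\[
N=\binom{\lfloor n/d\rfloor}{K}=\Theta(n^K),\qquad\theta=\log^{-C}n,\qquad\text{so that}\qquad m=O(\theta N^{d/2}).
\]
We write $f\lesssim g$, or $f\le\tO(g)$, if $f\le g\log^{O(1)}n$ with an exponent that does not depend on $C$. We choose $C$ last, so every quantity $\lesssim\theta^{\Omega(1)}$ is $o(1)$. ``With high probability'' means $1-n^{-\omega(1)}$ for events about the $A_t$. This allows union bounds over polynomially many events.

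Divide the $A_t$ by $\sqrt N$ and rescale the input accordingly. The coefficient $a_{t,S}$ of $x_S$ in $A_t$, for $|S|=K$, now has law $\mathcal N(0,1/N)$. Let $a_t^j\in\R^N$ list the $a_{t,S}$ with $S\subseteq X_j$, and put $\bar a_t^j=a_t^j/\|a_t^j\|$. We abbreviate $a_t=a_t^d$ when there is no mode superscript, and view $a_t$ as a multilinear form on $Z$. Powers of this form appear only inside $\ml(\cdot)$.

For $K$-sets $S_j\subseteq X_j$, let $T[S_1,\dots,S_d]$ be $1/d!$ times the coefficient of $x_{S_1}\cdots x_{S_d}$ in $P$. Define $\widehat T$ in the same way from $\widehat P$. Listing each $S_j$ in increasing order identifies $S_1\cup\dots\cup S_d$ with $[d]\times[K]$. We call $\{j\}\times[K]$ the $j$th \emph{block}. For a partition $\pi$ of $[d]\times[K]$ into $K$-sets, let $T_\pi^{(t)}[S_1,\dots,S_d]$ be the product of the $a_{t,S}$ over the parts $S$ of $\pi$. Expanding $A_t^d$ gives
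\[
T=\sum_\pi T_\pi,\qquad T_\pi=\sum_tT_\pi^{(t)} .
\]
The partition $\pi_0$ into blocks contributes $T_{\pi_0}=\sum_ta_t^1\otimes\dots\otimes a_t^d$.

\begin{algorithm}[Decomposing Random Power Sums]\label{alg:random}\mbox{}
\begin{enumerate}
\item \textbf{Approximate:} Apply sum-of-squares rounding and power iteration to $\widehat T$ to estimate each $a_t$.
\item \textbf{Refine:} Run a projected Newton iteration on the multilinear coefficients of $\widehat P$ within $Z$.
\item \textbf{Extend:} Find the remaining coefficients by $K$ rounds of least squares.
\end{enumerate}
\end{algorithm}

The analysis rests on two lemmas, proved in Section~\ref{sec:norms}. Define
\[
D_{\pi,j}(z)=\sum_t\|T_\pi^{(t)}(z^{-j})\|^2,\qquad \xi_t=\ip{a_t^{d-1},z^{d-1}},\qquad\eta_t=\prod_{j\le d-2}\ip{a_t^j,z^j}.
\]
Also put $R_t=\widehat T-a_t^1\otimes\dots\otimes a_t^d$ and $\delta_0=\theta^{1/2}N^{-1/4}$.

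\begin{lemma}[Tensor estimates]\label{lem:tensor}
With high probability the following hold for all choices of the indices.
\begin{enumerate}
\item[(a)] The numbers $|a_{t,S}|$, $|\|a_t^j\|-1|$ and $|\ip{a_s^j,a_t^j}|$ for $s\ne t$ are all $\lesssim N^{-1/2}$.
\item[(b)] $\mathcal U\vdash D_{\pi,j}\lesssim1$. If block $j$ is not a part of $\pi$, then $\mathcal U\vdash D_{\pi,j}\lesssim1/n$.
\item[(c)] $\mathcal U\vdash\|T_\pi(z^{-j})\|^2\le D_{\pi,j}+\tO(\theta^{1/2})$.
\item[(d)] For any polynomials $c_t(z)$ of bounded degree,
\[
\mathcal U\vdash\sum_{s\ne t}\ip{a_s^{d-1},a_t^{d-1}}\,c_sc_t\,\eta_s\eta_t\lesssim N^{-1/4}\sum_tc_t^2 .
\]
\item[(e)] For unit vectors $z^1,\dots,z^d$ we have $|R_t(z)|\lesssim1$. If $z^i=\bar a_t^i$ for some $i$, then $|R_t(z)|\lesssim\theta^{1/4}$. Finally, $\|R_t(\bar a_t^{-j})\|\lesssim\delta_0$.
\end{enumerate}
\end{lemma}

Every $\pi\ne\pi_0$ misses some block. So (b) and (c) give
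\begin{equation}\label{eq:crossing}
\mathcal U\vdash T_\pi(z)^2\lesssim\theta^{1/2}\qquad(\pi\ne\pi_0).
\end{equation}

\begin{lemma}[Singular values]\label{lem:jacobian}
With high probability the following hold.
\begin{enumerate}
\item[(a)] $\big\|[\ml((a_t)^i)]\big\|\lesssim1+\sqrt{m/N^i}$ for $1\le i\le d$.
\item[(b)] Let $Z'\subseteq Z$ with $|Z\setminus Z'|\le K$, and let $0\le k\le K$. For all multilinear forms $c_1,\dots,c_m$ of degree $k$ on $Z'$,
\[
\Big\|\sum_t\ml\big(c_t\,(a_t|_{Z'})^{d-1}\big)\Big\|^2\ge\Omega(1)\sum_t\|c_t\|^2 .
\]
\end{enumerate}
\end{lemma}

The three steps have the following guarantees. For even $d$ we allow ourselves to replace $A_t$ by $-A_t$. This changes neither $P$ nor the conclusions of Lemma~\ref{lem:jacobian}.

\begin{lemma}[Approximate recovery]\label{lem:approx}
With probability $1-o(1)$, Step 1 finds $u_1,\dots,u_m$ such that, after reordering, $\|u_t-a_t\|\lesssim\delta_0$ for all $t$.
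\end{lemma}

\begin{lemma}[Local convergence]\label{lem:local}
Given such $u_t$ and $\tau'>0$, Step 2 finds every $a_t$ to error $O(\|E\|)+\tau'$ in time polynomial in the input size and $\log(1/\tau')$.
\end{lemma}

\begin{lemma}[Extension]\label{lem:extend}
There is a constant $C_1$, independent of $C$, with the following property. If $\|E\|\le\nu\le n^{-C_1}$ and the $a_t$ are known to error $\nu$, then Step 3 finds the $A_t$ to error $n^{C_1}\nu$.
\end{lemma}

\paragraph{Putting things together}
Apply the three lemmas in turn with $\tau'=\min(\tau,1)\,n^{-C}$, and undo the scaling. For large $C$ this proves Theorem~\ref{thm:random}. The numerical primitives are linear algebra and convex optimization over bounded sets. All the certificates below have polynomially bounded coefficients, so polynomially many bits of precision suffice. \qed

\subsection{Proof of Lemma~\ref{lem:approx}: Approximate recovery}

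\paragraph{The certificate}
Let $\epsilon=\theta^{1/4}\log^{c}n$, where $c$ is a large constant independent of $C$. Consider the system
\[
\mathcal A=\mathcal U\cup\{\widehat T(z)\ge1-\epsilon\}.
\]
By Lemma~\ref{lem:tensor}(a,e), each tuple $(\bar a_t^1,\dots,\bar a_t^d)$ satisfies $\mathcal A$. All inequalities in this paragraph and the next are sum-of-squares consequences of $\mathcal A$.

Apply $p\le\epsilon/2+p^2/(2\epsilon)$ to $p=T_\pi(z)$ for $\pi\ne\pi_0$, and to $p=(\widehat T-T)(z)$. By \eqref{eq:crossing} and the bound on $E$, we get $T_{\pi_0}(z)\ge1-O(\epsilon)$. Put
\[
s_k=\sum_t\xi_t^2\eta_t^{2k}.
\]
We have $D_{\pi_0,d}=\sum_t\|a_t^d\|^2\xi_t^2\eta_t^2$. Hence Lemma~\ref{lem:tensor}(a,b) gives $s_1\lesssim1$, and part (c) gives
\[
2T_{\pi_0}(z)-1\le T_{\pi_0}(z)^2\le\|T_{\pi_0}(z^{-d})\|^2\le(1+\epsilon)s_1+\epsilon .
\]
Thus $s_1\ge1-O(\epsilon)$.

Next we double the exponent. Let $k=O(1)$ and $c_t=\xi_t\eta_t^{2k-1}$. Since $\eta_t^2\le2$, we have $\sum_tc_t^2\le O(s_1)\lesssim1$. Also $s_k=\ip{z^{d-1},\sum_tc_t\eta_ta_t^{d-1}}$. Lemma~\ref{lem:tensor}(a,d) therefore gives
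\[
2s_k-1\le s_k^2\le\Big\|\sum_tc_t\eta_ta_t^{d-1}\Big\|^2\le(1+\epsilon)s_{2k}+\epsilon .
\]
Fix a power of two $r\ge d+2$. By induction $s_{2r}\ge1-O(\epsilon)$. As $\xi_t^2\le1+\epsilon$, we conclude that
\begin{equation}\label{eq:cert}
\mathcal A\vdash\sum_t\eta_t^{4r}\ge1-O(\epsilon).
\end{equation}

\paragraph{Rounding}
Let $Q(z)=(z^1\otimes\dots\otimes z^{d-2})^{\otimes r}$ and $b_t=Q(\bar a_t^1,\dots,\bar a_t^d)$. The $b_t$ are unit vectors with pairwise inner products $\lesssim N^{-r/2}$. Gershgorin's theorem gives $\|\sum_tb_tb_t^\top\|\le1+\epsilon$. Moreover $\ip{b_t,Q(z)}$ is $\eta_t^r$ times a constant $1\pm O(\epsilon)$. So \eqref{eq:cert} is the remaining hypothesis of Fact~\ref{fact:mss}, with $O(\epsilon)$ in place of $\epsilon$.

Since the $b_t$ are nearly orthonormal, we obtain exactly one vector within $O(\sqrt\epsilon)$ of each $\pm b_t$. Top singular vectors of its flattenings give unit vectors $z^1,\dots,z^{d-2}$ within $O(\sqrt\epsilon)$ of $\pm\bar a_t^1,\dots,\pm\bar a_t^{d-2}$. Contract $\widehat T$ with them. By Lemma~\ref{lem:tensor}(e), the resulting matrix is within $\tO(\theta^{1/8})$ of $\pm\bar a_t^{d-1}(\bar a_t^d)^\top$ in spectral norm. Its top singular vectors supply $z^{d-1}$ and $z^d$. All $d$ modes now have error $\lesssim\theta^{1/8}$, up to sign.

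\paragraph{Power iteration}
Simultaneously replace each $z^j$ by the unit vector in the direction of $\widehat T(z^{-j})$. Signs of the inputs affect only signs of the outputs. So we may assume that $z^i=\bar a_t^i+\Delta^i$ with all $\|\Delta^i\|\le\rho$. Expand $R_t(z^{-j})$ multilinearly. One term has no $\Delta$, one has only $\Delta$'s, and the rest have both a $\Delta$ and an $\bar a_t^i$. Since $d-1\ge2$, Lemma~\ref{lem:tensor}(e) gives
\[
\|R_t(z^{-j})\|\lesssim\delta_0+\theta^{1/4}\rho+\rho^2 .
\]
The rest of $\widehat T(z^{-j})$ is $(1\pm o(1))\bar a_t^j$. For $\rho\lesssim\theta^{1/8}$, the new error is thus at most $\rho/2+\tO(\delta_0)$. After $O(\log n)$ steps, $u_t=z^d$ satisfies $\|u_t-\sigma_ta_t\|\lesssim\delta_0$ for a sign $\sigma_t$.

\paragraph{Signs}
For even $d$ we are done. For odd $d$, take disjoint sets $Z_1,\dots,Z_d\subseteq Z$ of size $\lfloor|Z|/d\rfloor$. Build $\widehat T'$ from them as $\widehat T$ was built from the $X_j$. Lemma~\ref{lem:tensor} applies to $\widehat T'$ after a constant rescaling. Its part (e) gives
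\[
\widehat T'(u_t|_{Z_1},\dots,u_t|_{Z_d})=\sigma_t^d\prod_j\|a_t|_{Z_j}\|^2+o(1).
\]
The product is $\Omega(1)$, so this number reveals $\sigma_t$. \qed

\subsection{Proof of Lemma~\ref{lem:local}: Local convergence}

For a matrix $b=[b_t]$ of multilinear forms of degree $K$ on $Z$, let $F(b)=\sum_t\ml((b_t)^d)$. Put $a=[a_t]$. The input gives $\widehat F$ with $\|\widehat F-F(a)\|\le\|E\|$. The derivative of $F$ is
\[
J_b\Delta=d\sum_t\ml\big((b_t)^{d-1}\Delta_t\big).
\]
By Lemma~\ref{lem:jacobian}(b), $\|J_a\Delta\|\ge\Omega(1)\|\Delta\|_F$. Define the convex set
\[
\mathcal C=\{b:\ \|b_t-u_t\|\le\delta\text{ for all }t,\ \ \|b\|\le\Lambda\},\qquad\delta=\tO(\delta_0),\quad\Lambda=\tO(N^{(d-2)/4}).
\]
By Lemmas~\ref{lem:approx} and~\ref{lem:jacobian}(a), the logarithmic factors can be chosen so that $\mathcal C$ contains a ball of radius $\delta/2$ around $a$. We claim that
\begin{equation}\label{eq:flat}
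\|J_b-J_a\|\lesssim\theta^{1/2}\qquad\text{for every }b\in\mathcal C .
\end{equation}

Let $\Gamma=b-a$, so that $\|\Gamma_t\|\le2\delta$ and $\|\Gamma\|\le2\Lambda$. The vector $(J_b-J_a)\Delta$ is a linear combination, with bounded coefficients, of
\[
\sum_t\ml\big((a_t)^{d-1-i}\,\Gamma_t^i\,\Delta_t\big),\qquad1\le i\le d-1 .
\]
We use the boundedness of multiplication and the inequality
\[
\Big\|\sum_tf_t\otimes g_t\Big\|\le\|[f_t]\|\Big(\sum_t\|g_t\|^2\Big)^{1/2}.
\]
For $i\le d-2$, take $f_t=\ml((a_t)^{d-1-i})$ and $g_t=\Gamma_t^{\otimes i}\otimes\Delta_t$. By Lemma~\ref{lem:jacobian}(a), the term is at most $\|\Delta\|_F$ times
\[
\tO\Big(\delta^i\big(1+\sqrt{m/N^{d-1-i}}\big)\Big)\lesssim\delta^i+\theta^{i/2}N^{(i+2-d)/4}\lesssim\theta^{1/2}.
\]
For $i=d-1$, take $f_t=\Gamma_t$ and $g_t=\Gamma_t^{\otimes(d-2)}\otimes\Delta_t$. The factor is $O(\Lambda\delta^{d-2})\lesssim\theta^{(d-2)/2}$. This proves \eqref{eq:flat}.

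Find any $b^0\in\mathcal C$ and put $J=J_{b^0}$. By \eqref{eq:flat}, $J$ is injective and its pseudoinverse satisfies $\|J^\dagger\|=O(1)$. Starting from $b^0$, iterate
\[
b\ \longleftarrow\ \mathrm{Proj}_{\mathcal C}\big(b+J^\dagger(\widehat F-F(b))\big),
\]
where the projection is in Frobenius norm. We have $F(b)-F(a)=\bar J(b-a)$, where $\bar J$ is the average of the derivative along the segment from $a$ to $b$. This segment lies in $\mathcal C$, so $\|J-\bar J\|=o(1)$. Before projection, the new error is
\[
J^\dagger(J-\bar J)(b-a)+J^\dagger(\widehat F-F(a)).
\]
Its norm is at most $\frac12\|b-a\|_F+O(\|E\|)$. Projection onto $\mathcal C$ does not increase the distance to $a$. Hence $O(\log(n/\tau'))$ iterations suffice. \qed

\subsection{Proof of Lemma~\ref{lem:extend}: Extension}

Homogenize with a new variable outside $Z$. Every monomial is uniquely $x^\alpha x_S$, where $S$ is the set of variables of $Z$ that occur with exponent exactly one. Call $|\alpha|$ its \emph{height}. The coefficients of $A_t$ of height zero form $a_t$. We find the others by induction on height.

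Fix such an $\alpha$ with $1\le|\alpha|\le K$, and let $Z'=Z\setminus\mathrm{supp}(\alpha)$. Let $c_t$ be the multilinear form on $Z'$ whose coefficient on $x_S$ is the coefficient of $x^\alpha x_S$ in $A_t$. Consider the coefficients of $P$ on $x^\alpha x_I$ with $I\subseteq Z'$. Each contribution is a product of $d$ monomials $x^\beta x_S$ with $\beta\le\alpha$ and $S\subseteq I$. The products in which some factor has $\beta=\alpha$ sum to
\[
d\,x^\alpha\sum_t\ml\big(c_t\,(a_t|_{Z'})^{d-1}\big).
\]
In every other product, all factors have height below $|\alpha|$ and are already known. Subtracting these leaves a linear system for the $c_t$. By Lemma~\ref{lem:jacobian}(b), its smallest singular value is $\Omega(1)$.

The matrix and the subtracted terms are polynomials of degree at most $d$ in known coefficients. They have $n^{O(1)}$ terms, and all coefficients have size $n^{O(1)}$. While the error is at most $n^{-O(1)}$, least squares therefore multiplies it by at most $n^{O(1)}$. There are $K$ rounds. \qed

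\section{Decomposing Power-Sums of Smoothed Polynomials}

Let $S^i(Y)$ be the space of forms of degree $i$ in the variables $Y$. Fix an admissible $k$ attaining $\gamma=\gamma(K,d)$, and put
\[
D=d-k,\qquad j=k(K-1),\qquad\ell=\lceil n^{k/(Kd-k)}\rceil .
\]
Then $\ell=o(n)$, and both $\ell^{KD}$ and $(n/\ell^{K-1})^k$ are $\Theta(n^\gamma)$. Assume $m\le cn^\gamma$ with $c$ small.

A property holds \emph{generically} if it holds outside the zero set of a nonzero polynomial of degree $n^{O(1)}$ in the coefficients of the $A_t$. Our matrices have polynomial size and entries of bounded degree in these coefficients. So a lower bound on rank at one complex point holds generically.

Fix a set $Y_0$ of $\ell+1$ variables and a variable $w\in Y_0$. Below, $Y$ ranges over the supersets of $Y_0$ with at most $KD$ further variables. For each $Y$, fix a disjoint set $X$ of $\lfloor n/2\rfloor$ variables. Let $B_t=A_t|_Y$ be the result of setting the variables outside $Y$ to zero, and let $\bar B_t=B_t|_{w=0}$.

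\begin{algorithm}[Decomposing Generic Power Sums]\mbox{}
\begin{enumerate}
\item \textbf{Restricted partials:} For each $Y$, compute the span $\mathcal V_Y$ of the order-$k$ derivatives of $P$ in the variables $X$, restricted to $Y$.
\item \textbf{Divide:} Compute $\mathcal W_Y=\{f\in S^{KD}(Y):w^jf\in\mathcal V_Y\}$.
\item \textbf{Glue:} Combine the $\mathcal W_Y$ into $\mathcal W=\spn\{A_t^D\}$.
\item \textbf{Separate:} Recover the $A_t$ from $\mathcal W$ and $P$.
\end{enumerate}
\end{algorithm}

\begin{lemma}[Restricted partials]\label{lem:partials}
Generically, $\mathcal V_Y=\sum_tB_t^D\,S^j(Y)$.
\end{lemma}

\begin{lemma}[Syzygies]\label{lem:syz}
Generically, the following holds. If $\sum_t\bar B_t^Dg_t=0$ with $g_t\in S^i(Y\setminus w)$ and $i\le j$, then $g_t=\sum_sh_{st}\bar B_s^D$ for forms $h_{st}=-h_{ts}$ of degree $i-KD$. (If $i<KD$, this says that all $g_t=0$.) When $D=1$, the products $A_rA_sA_t$ with $r\le s\le t$ are also linearly independent.
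\end{lemma}

\begin{lemma}[Separation]\label{lem:separate}
Generically, the $A_t$ can be computed from $P$ and $\mathcal W$ in polynomial time, up to order and, for even $d$, signs.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:smoothed}]
Let $\Psi$ be the product of the polynomials supplied by the three lemmas, over all $Y$. We first show that $\mathcal W_Y=\spn\{B_t^D\}$. One inclusion follows from Lemma~\ref{lem:partials}. For the other, suppose that $w^if=\sum_tB_t^Dg_t$ with $1\le i\le j$ and $\deg g_t=i$. Set $w=0$ and take the $h_{st}$ from Lemma~\ref{lem:syz}. Subtracting $\sum_sh_{st}B_s^D$ from $g_t$ leaves the sum unchanged and makes every $g_t$ divisible by $w$. Divide by $w$ and repeat. At $i=0$ we get $f\in\spn\{B_t^D\}$.

The forms $A_t^D|_{Y_0}$ are independent by the case $i=0$ of Lemma~\ref{lem:syz}. So restriction is an isomorphism from $\mathcal W$, and from each $\mathcal W_Y$, onto $\mathcal W_{Y_0}$. Fix a basis of $\mathcal W_{Y_0}$. To find the coefficient of a monomial in its lift to $\mathcal W$, lift it to $\mathcal W_Y$ for a set $Y$ containing the variables of that monomial. This computes $\mathcal W$ by rational linear algebra, and Lemma~\ref{lem:separate} finishes the proof.
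\end{proof}

\subsection{Proof of Lemma~\ref{lem:partials}: Restricted partials}

Let $R$ be a homogeneous differential operator of order $k$ in $X$ with constant coefficients. The Leibniz rule gives $(RP)|_Y=\sum_tB_t^Dg_t(R)$, where $g_t(R)\in S^j(Y)$ is polynomial in the coefficients of $A_t$. It suffices to find one instance for which $R\mapsto(g_t(R))_t$ maps onto $S^j(Y)^m$.

Let $y^\mu$ range over the monomials of degree $K-1$ in $Y$. Choose distinct variables $x_{\mu,i}\in X$ for $i\le q$, where $q=\Theta(n/\ell^{K-1})$. Since $m\le\binom{q+k-1}k$, there are $v_t\in\R^q$ such that the forms $\ip{v_t,u}^k$ in $u=(u_1,\dots,u_q)$ are independent. Take any nonzero $B_t$ and set
\[
A_t=B_t(y)+L_t(x,y),\qquad L_t=\sum_\mu y^\mu\sum_iv_{t,i}\,x_{\mu,i}.
\]
Then $g_t(R)=\binom dkR(L_t^k)$. Write $L_t^k=\sum_{|\nu|=j}y^\nu p_{t,\nu}(x)$. The map is onto if the $p_{t,\nu}$ are independent. Under the substitution $x_{\mu,i}=z^\mu u_i$, the form $p_{t,\nu}$ becomes a positive multiple of $z^\nu\ip{v_t,u}^k$. These polynomials are independent. \qed

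\subsection{Proof of Lemma~\ref{lem:syz}: Syzygies}

The next lemma is due to Nenashev~\cite{Nen17} for ideals of forms; see~\cite{BC23} for general representations. We include its short proof.

\begin{lemma}\label{lem:nenashev}
Let $V$ be the space of complex forms of a given degree in a given set of variables, and let $L\subseteq V$ have dimension $r$. If $(m+r)r\le\dim V$, then $m$ general translates of $L$ under linear changes of variables are linearly independent.
\end{lemma}

\begin{proof}
Let $e_i=\dim(L_0\cap(L_1+\dots+L_i))$ for general translates. This sequence is nondecreasing and bounded by $r$. If the conclusion fails, then $e_{m-1}\ge1$. Hence $e_i=e_{i+1}\ge1$ for some $i\le m+r-2$.

Adding one general translate to $L_1+\dots+L_i$ then leaves the intersection $U$ with $L_0$ unchanged. So does exchanging one summand for a general translate. After $i$ exchanges, $U\subseteq W:=L'_1+\dots+L'_i$ for all general $L'_1,\dots,L'_i$. Fix one general tuple. Its translate by a general $g$ is again general, so $g^{-1}U\subseteq W$ for general $g$, and thus for all $g$. Since $V$ is irreducible and $U\ne0$, we get $W=V$. But $\dim W\le ir<\dim V$.
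\end{proof}

\paragraph{The case $D\ge2$}
Admissibility says that $j<KD$. Apply Lemma~\ref{lem:nenashev} to $L=B^DS^j(Y\setminus w)$ for any nonzero form $B$ of degree $K$. Here $r=\Theta(\ell^j)$ and $\dim V/r=\Theta(\ell^{KD})$, so the hypothesis holds for small $c$. Thus generically there is no nonzero syzygy of degree $j$. Multiplying by a power of a variable excludes lower degrees too.

\paragraph{The case $D=1$}
Now $d=3$ and $j=2K-2$. Let $c_0=\binom{3K}K$ and $q=\lfloor\ell/c_0\rfloor$. Choose distinct variables $y_{p,i}\in Y\setminus w$ for $p\le c_0$ and $i\le q$. For each $K$-set $S\subseteq[q]$, define
\[
f_S=\sum_{p\le c_0}\prod_{i\in S}y_{p,i}.
\]
As $m\le\binom qK$, we can take the $A_t$ to be distinct $f_S$. Unused variables do not affect the assertions, and we ignore them.

Grade the ring by giving $y_{p,i}$ the $i$th unit vector as its degree. Each $f_S$ is homogeneous. A syzygy of degree at most $j$, or a cubic relation among the $f_S$, has total degree at most $3K$. Each of its homogeneous components therefore involves only the $f_S$ with $S$ inside some set $I$ of at most $3K$ indices.

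Assign distinct values $p(S)\le c_0$ to the $K$-subsets $S$ of $I$. Give weight one to $y_{p(S),i}$ for $i\in S$, and weight zero to all other variables. In a monomial order refining this weight, the leading monomial of $f_S$ is $\prod_{i\in S}y_{p(S),i}$. These monomials are pairwise coprime, so these $f_S$ form a regular sequence. A regular sequence of forms is algebraically independent and has only Koszul syzygies. Both assertions thus hold at this point.

Independence is a rank condition. The assertion about syzygies says that the complex $(h_{st})\mapsto(g_t)\mapsto\sum_t\bar B_tg_t$ is exact in the middle. This means that the ranks of the two maps sum to their largest possible value, so it also holds generically. \qed

\subsection{Proof of Lemma~\ref{lem:separate}: Separation}

Let $f_i=\sum_tM_{it}A_t^D$, for $i\le m$, be the known basis of $\mathcal W$. The matrix $M$ is invertible and unknown.

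\paragraph{The case $D=1$}
By Lemma~\ref{lem:syz}, there is a unique cubic $p$ with $P=p(f_1,\dots,f_m)$, and a linear system finds it. It is a sum of cubes of $m$ independent rational linear forms, which express the $A_t$ in the basis $f_i$. Jennrich's algorithm~\cite{LRA93} recovers them.

\paragraph{The case $D\ge2$}
Expand in the last variable:
\[
A_t=\bar A_t+x_n\lambda_t+O(x_n^2),\qquad f_i=f_i^0+Dx_nf_i^1+O(x_n^2).
\]
Solve the linear system
\begin{equation}\label{eq:separate}
\sum_i(f_i^0F_i-f_i^1G_i)=0
\end{equation}
for forms $F_i$ of degree $K-1$ and $G_i$ of degree $K$ in $x_1,\dots,x_{n-1}$. With $F'=M^\top F$ and $G'=M^\top G$, it reads
\[
\sum_t\bar A_t^{D-1}(\bar A_tF'_t-\lambda_tG'_t)=0 .
\]
It has the solutions $(F'_t,G'_t)=\beta_t(\lambda_t,\bar A_t)$ for scalars $\beta_t$. Generically there are no others. To see this, apply Lemma~\ref{lem:nenashev} to
\[
L=A^{D-1}(A\,S^{K-1}+\lambda\,S^K),
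\]
where $A$ and $\lambda$ are coprime of degrees $K$ and $K-1$. Here $r=\Theta(n^K)$ and $\dim V/r=\Theta(n^{KD-1})$. We have $K<KD-1$. Also $Kd-k=KD+j>2k$, so $\gamma<KD/2\le KD-1$, and the lemma applies. At general translates of $(A,\lambda)$, each summand must therefore vanish. Coprimality then forces the stated form. The resulting bound on the dimension of the kernel holds generically.

Take a basis of the $m$-dimensional solution space of \eqref{eq:separate}. Let $\mathbf G(y)$ be the matrix whose columns are its $G$-parts evaluated at $y$. Then
\[
\mathbf G(y)=M^{-\top}\mathrm{diag}(\bar A_t(y))\,H
\]
for a fixed invertible $H$. Generically the $A_t(e_1)$ are nonzero and the ratios $A_t(e_2)/A_t(e_1)$ are distinct. These rational ratios are the eigenvalues of $\mathbf G(e_2)\mathbf G(e_1)^{-1}$. Its eigenvectors $v$ are the columns of $M^{-\top}$ up to scale, so each $\sum_iv_if_i$ is a nonzero multiple of one $A_t^D$.

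Normalize this multiple to $(A_t/A_t(e_1))^D$. Setting $x_1=1$ and expanding the $D$th root as a power series to degree $K$ gives $A_t/A_t(e_1)$. The $A_t^d$ are generically independent, because $d$th powers span all forms of degree $Kd$. So writing $P$ as a combination of the $(A_t/A_t(e_1))^d$ determines each $A_t(e_1)^d$. Taking rational $d$th roots finishes the recovery. \qed

\section{Norm Bounds for Structured Random Matrices}\label{sec:norms}

We return to the notation of Section~\ref{sec:random}.

\subsection{Preliminaries for graph matrices}

A \emph{shape} has a vertex set $\mathcal V$ of bounded size. A \emph{component vertex} takes labels in $[m]$ and has weight $m$, or has one fixed label and weight $1$. A \emph{variable vertex} takes labels in $[n]$ and has weight $n$. Let $w(H)$ be the product of the weights in $H\subseteq\mathcal V$.

There are $k=O(1)$ edges, each consisting of one component vertex and $K$ variable vertices. There are also sets $U,V\subseteq\mathcal V$ of row and column vertices. Every vertex lies in an edge or in $U\cup V$. Two vertices are adjacent if they share an edge. A \emph{separator} is a set that meets every path from $U$ to $V$, including paths of length zero.

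A labeling $\phi$ is \emph{proper} if it maps the edges to $k$ distinct pairs $(t,S)$ with $|S|=K$. Any fixed set $\Phi$ of proper labelings defines a matrix
\[
M[u,v]=\sum_{\phi\in\Phi:\ \phi|_U=u,\ \phi|_V=v}\ \prod_ea_{\phi(e)} .
\]

\begin{lemma}[Separator bound]\label{lem:shape}
With high probability, $\|M\|^2\lesssim N^{-k}\,w(\mathcal V)/\min_Hw(H)$, where $H$ ranges over the separators.
\end{lemma}

\begin{proof}
Split $\Phi$ into $O(1)$ classes according to the relative order of the variable labels, and treat one class. Then the pair $\phi(e)$ determines the label of each vertex of $e$.

Number the edges, and give each pair $(t,S)$ an independent uniform color in $[k]$. For a coloring $\chi$, let $M_\chi$ keep the labelings in which edge $i$ receives color $i$ for every $i$. Properness gives $M=k^k\E_\chi M_\chi$. By Jensen's inequality it suffices to bound the moments of each $M_\chi$.

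The matrix $M_\chi$ is multilinear in $k$ independent Gaussian families. Applying Fact~\ref{fact:nck} to them in turn gives
\[
\E\|M_\chi\|_p^p\le(p/N)^{kp/2}\sum_{I\subseteq[k]}\|M_I\|_p^p .
\]
Here $M_I$ is a deterministic matrix. Its rows record the labels of $U_I=U\cup\bigcup_{i\in I}e_i$, and its columns record those of $V_I=V\cup\bigcup_{i\notin I}e_i$. Since $U_I\cup V_I=\mathcal V$, its entries are $0$ or $1$. A nonzero entry requires agreement on $H=U_I\cap V_I$. So $M_I$ is dominated entrywise by a direct sum of all-ones blocks, and $\|M_I\|^2\le w(\mathcal V)/w(H)$.

The set $H$ is a separator. On a path from $U$ to $V$, take the last vertex in $U_I$. Either it is the endpoint, or the next edge is not indexed by $I$. In both cases it lies in $V_I$. All matrices have polynomial size, so Markov's inequality with even $p\approx\log^2n$ completes the proof.
\end{proof}

A block of $K$ variable vertices has weight $\Theta(N)$. Put $h=\lfloor(d-1)/2\rfloor$. We will repeatedly use
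\[
m/N^{h+1}=O(\theta),\qquad m/N^{d-1}=O(\theta N^{-1/2}),\qquad m^2/N^d=O(\theta^2).
\]
In the shapes below, edges at the same component vertex have different sets of variable labels. Different component vertices have different labels. So all labelings are proper.

\subsection{Proof of Lemma~\ref{lem:tensor}: Tensor estimates}

Part (a) is standard Gaussian concentration.

\paragraph{Part (b)}
We have $D_{\pi,j}=\|M\bigotimes_{i\ne j}z^i\|^2$. The shape of $M$ has a vertex $t$, the $d$ blocks, and $d$ edges given by $\pi$. Its row vertices are $t$ and block $j$, and its column vertices are the other blocks. Thus $\|M\|^2\lesssim m/w(H)$ for a lightest separator $H$.

If $t\notin H$, then $H$ contains all column vertices, and the bound is $m/N^{d-1}=O(1/n)$. If $t\in H$, the bound is at most $1$. When block $j$ is not a part of $\pi$, some edge meets both block $j$ and another block. Then $H$ also contains a variable vertex, and the bound is $1/n$.

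\paragraph{Part (c)}
We must bound $\sum_{s\ne t}\ip{T_\pi^{(s)}(z^{-j}),T_\pi^{(t)}(z^{-j})}$. Split the blocks other than $j$ into a group $I$ of $h$ blocks and a group $J$ of $d-1-h\ge h$ blocks. The shape has one copy of block $j$, groups $I,J$ adjacent to $s$, and copies $I',J'$ adjacent to $t$. Block $j$ is adjacent to both $s$ and $t$. Take $U=I\cup J'$ and $V=J\cup I'$. Our sum is then a bilinear form of $M$ in two tensor products of the $z^i$, so $\mathcal U$ proves that it is at most $\|M\|$.

There are $2d$ edges and $2d-1$ blocks. Hence $\|M\|^2\lesssim m^2/(Nw(H))$, and there are three cases.
\begin{itemize}
\item If $s,t\in H$, the bound is $1/N$.
\item If $s\in H$ and $t\notin H$, the paths through $t$ force $H$ to contain $I'$ or $J'$. The bound is $O(m/N^{h+1})$. The reverse case is symmetric.
\item If $s,t\notin H$, then $H$ contains $I$ or $J$, and also $I'$ or $J'$. If it contains $J$ or $J'$, it contains at least $d-1$ blocks. Otherwise the paths from $J'$ through $t$, block $j$ and $s$ to $J$ force it to contain block $j$. It then contains $2h+1\ge d-1$ blocks. The bound is $O(m^2/N^d)$.
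\end{itemize}
So $\|M\|\lesssim\theta^{1/2}$ for every $\pi$.

\paragraph{Part (d)}
Let $y_t=\bigotimes_{i\le d-2}a_t^i$. Let $M$ be the block matrix whose $(s,t)$ block is $\ip{a_s^{d-1},a_t^{d-1}}\,y_ty_s^\top$ for $s\ne t$, and zero for $s=t$. The sum in (d) is the quadratic form of $M$ at the vector $(c_t\,z^1\otimes\dots\otimes z^{d-2})_t$. Under $\mathcal U$, this vector has squared norm $\sum_tc_t^2$.

The row vertices are $s$ and $d-2$ blocks adjacent to $t$. The column vertices are $t$ and $d-2$ blocks adjacent to $s$. One further block is adjacent to both, and there are $2d-2$ edges. Thus $\|M\|^2\lesssim m^2/(Nw(H))$. If $H$ contains both of $s,t$, the bound is $1/N$. If it contains exactly one, it also contains $d-2$ blocks, and the bound is $m/N^{d-1}$. If it contains neither, it contains all $2d-3$ blocks, and the bound is $m^2/N^{2d-2}$. Hence $\|M\|\lesssim N^{-1/4}$.

\paragraph{Part (e)}
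The error $\widehat T-T$ has Frobenius norm at most $1/N$ and is negligible throughout. By (a), we may use $a_t^i$ in place of $\bar a_t^i$. The first claim follows from (a), (b) and (c).

For the second, \eqref{eq:crossing} handles all $\pi\ne\pi_0$. It remains to bound $\sum_{s\ne t}\ip{a_s^i,a_t^i}\bigotimes_{j\ne i}a_s^j$ with $t$ fixed. Flatten this tensor with $h$ blocks as rows and $d-1-h$ as columns. Its shape has $d+1$ edges and $d$ blocks, so its squared norm is $\lesssim m/(Nw(H))$. A separator contains $s$ or at least $h$ blocks. This gives $\lesssim1/N+m/N^{h+1}\lesssim\theta$.

For the third claim we bound vectors. Their shapes have $V=\emptyset$, so the empty set is a separator. For each $\pi$, the vector $\sum_{s\ne t}T_\pi^{(s)}(a_t^{-j})$ has $2d-1$ edges and $d$ blocks. Its squared norm is $\lesssim m/N^{d-1}\lesssim\delta_0^2$.

It remains to treat $T_\pi^{(t)}(a_t^{-j})$ for $\pi\ne\pi_0$. Each block $i\ne j$ that is a part of $\pi$ contributes a scalar factor $\|a_t^i\|^2=O(1)$. Remove these blocks. At least two blocks are not parts of $\pi$, so $p\ge2$ blocks remain, including block $j$. They carry $p$ edges from $\pi$ and $p-1$ edges from $a_t^{-j}$, and these edges are all distinct. The squared norm is $\lesssim N^{-(2p-1)}N^p\le1/N\lesssim\delta_0^2$. \qed

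\subsection{Proof of Lemma~\ref{lem:jacobian}: Singular values}

\paragraph{Part (a)}
The matrix is a sum of $O(1)$ shapes, one for each way to split an increasing list of $iK$ variables into $K$-sets. Each has $iK$ row vertices, all adjacent to the single column vertex $t$. A separator contains $t$ or all row vertices. So the squared norm is $\lesssim\max(1,m/N^i)$.

\paragraph{Part (b), diagonal terms}
Write $f_t=a_t|_{Z'}$. Lemma~\ref{lem:tensor}(a) gives $\|f_t\|\ge1/2$. Let $g$ be any multilinear form of bounded degree on $Z'$. Each non-multilinear coefficient of $f_tg$ is a sum of $O(1)$ products $a_{t,S}\,g_I$ with $S\cap I\ne\emptyset$. Therefore
\[
\|f_tg-\ml(f_tg)\|^2\le O(1)\sum_Ig_I^2\sum_{S\cap I\ne\emptyset}a_{t,S}^2\lesssim\|g\|^2/n .
\]
With \eqref{eq:bombieri} this gives $\|\ml(f_tg)\|\ge\Omega(1)\|g\|$. Applying it $d-1$ times, we obtain $\|\ml(c_tf_t^{d-1})\|\ge\Omega(1)\|c_t\|$.

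\paragraph{Part (b), off-diagonal terms}
Let $p_t=\ml(f_t^{d-1})$. The cross terms $\sum_{s\ne t}\ip{\ml(c_sp_s),\ml(c_tp_t)}$ are the quadratic form of the matrix
\[
M[(s,S),(t,S')]=\mathbf 1_{s\ne t}\sum_{I\supseteq S\cup S'}p_s[I\setminus S]\;p_t[I\setminus S'] .
\]
Here $|S|=|S'|=k$, and $I\subseteq Z'$ has size $k+(d-1)K$. List $I$ in increasing order. Fix the positions of $S$ and $S'$, and the partitions of $I\setminus S$ and $I\setminus S'$ into $K$-sets. This splits $M$ into $O(1)$ shapes with $2d-2$ edges. Each has squared norm
\[
\lesssim\frac{m^2n^k}{N^{d-1}w(H)} .
\]
Every vertex of $I$ is a row vertex or is adjacent to the row vertex $s$. It is also a column vertex or is adjacent to the column vertex $t$.
\begin{itemize}
\item If $s,t\in H$, the bound is $n^k/N^{d-1}=O(1/N)$.
\item If $s\in H$ and $t\notin H$, then $S\subseteq H$, and the bound is $m/N^{d-1}$. The reverse case is symmetric.
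\item If $s,t\notin H$, then $I\subseteq H$, and the bound is $O(m^2/N^{2d-2})$.
\end{itemize}
Thus $\|M\|\lesssim N^{-1/4}$, and the diagonal terms dominate. A union bound over $Z'$ and $k$ completes the proof. \qed

\end{document}
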